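\documentclass[12pt]{article}

\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\pend}{\hfill $\square$}
\newcommand{\cb}[1]{\left\{ #1 \right\}}
\newcommand{\norm}[1]{\left\| #1 \right\|_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NB}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\triup}{\vartriangle}

\begin{document}

\title{Hull Operators and the Dimension of Products of Ordered Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

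\begin{abstract}
The dimension of an ordered set is the least number of scalar functions which represent it. Kelly and Trotter conjectured that $\dim(P \times Q) \geq \dim P + \dim Q - 2$. By means of hull operators and approximate infimizers generated by families of scalar functions, it is shown that for every finite ordered set $Q$ and every $n \geq \dim Q + 6$ there is a finite ordered set $P$ with $\dim(P \times Q) = \dim P = n$. Hence the conjecture is false. For factors of dimensions $m \leq n$, all possible dimensions of the product are found if $n \geq m+6$, and the smallest one is determined up to an additive error of six in the remaining cases. Moreover, for each $n$ there is an ordered set of dimension $n$ whose square has dimension at most $n+6$.
\end{abstract}

\medskip\noindent
{\bf Keywords} order dimension, product order, Kelly--Trotter conjecture, hull operator, approximate infimizer, multi-utility representation

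\medskip\noindent
{\bf Mathematics Subject Classification} 06A07, 06A15, 05C15

\section{Introduction}

Two finite partially ordered sets (posets) $P$, $Q$ and their product $P \times Q$ with the componentwise order are the objects of this paper. Each of them can be represented by a family of monotone real-valued functions. The least size of such a family is the dimension introduced by Dushnik and Miller \cite{DushnikMiller41}. In economic terms, it is the number of utilities needed to describe an incomplete preference (see \cite{Ok02}), and $P \times Q$ carries the Pareto order of two agents who choose independently. Since both factors embed into the product, and since representing families for the factors can be put side by side, one has
\begin{equation}
\label{EqTrivial}
\max\cb{\dim P, \dim Q} \leq \dim(P \times Q) \leq \dim P + \dim Q.
\end{equation}

The classical results point to the upper bound. It is attained if each factor has a least and a greatest element and these are distinct, a theorem of Baker (see \cite{KellyTrotter82, Trotter92}). The conjecture of Kelly and Trotter \cite{KellyTrotter82} from 1982 states that it is never missed by more than two:
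\begin{equation}
\label{EqKT}
\dim(P \times Q) \geq \dim P + \dim Q - 2.
\end{equation}
Trotter \cite{Trotter85} showed that equality in \eqref{EqKT} occurs in every dimension $n \geq 3$, and Reuter \cite{Reuter89} proved that the square of a three-dimensional poset is at least four-dimensional. The latest account of the problem known to us is Bergman's \cite{Bergman23}, who reports that no pair violating \eqref{EqKT} was known. Behind the conjecture is the wider question of how close the dimension of a product can come to the lower bound in \eqref{EqTrivial}.

Our main result says that the lower bound is attained, even if the smaller factor is prescribed: for every finite poset $Q$ and every $n \geq \dim Q + 6$ there is a finite poset $P$ with
\[
\dim(P \times Q) = \dim P = n.
\]
So every finite poset of dimension at least three is a factor in a counterexample to \eqref{EqKT}. If the dimensions of the factors differ by six or more, all values permitted by \eqref{EqTrivial} occur. If they are closer, the lower bound can be met up to an error of six, and this is also true for squares.

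The terminology is taken from set optimization. Crespi, Hamel, Rocca and Schrage \cite{CHRS18} start with a family of scalar functions, extend its members to sets by taking infima, and obtain from these extensions a hull operator, an order for sets and a concept of approximate infimizers. They do not consider dimension. We construct $P$ as a collection of sets and use two families. The first has only six members, and its hull operator adds at most one point to each of the sets. The second has $n-6$ members and cuts off the added point by a fixed margin, while every point of the set is an approximate infimizer for it. The last property leaves room to add the functions which represent $Q$ to those of the second family, so that no new functions are needed.

Section \ref{SecDim} links hull operators to dimension. The six functions are constructed in Section \ref{SecGraphs}, and Section \ref{SecProducts} contains the second family, the main theorem and its consequences. Apart from standard facts on dimension, the proofs rely on two cited results, the theorems of Hales--Jewett and of Lyusternik--Shnirel'man. The origins of the constructions are discussed in remarks along the way.

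\section{Order dimension via families of scalar functions}
\label{SecDim}

All posets are finite and nonempty. A nonempty family $\Phi$ of real-valued functions on a poset $(Q, \leq)$ is called {\em representing} if
\[
q \leq q' \quad \Leftrightarrow \quad \forall \vp \in \Phi \colon \vp(q) \leq \vp(q').
\]
Repetitions in a family are allowed. The least size of a representing family is $\dim Q$. This agrees with the definition by linear extensions, see \cite{Trotter92}.

Let $Z$ be a finite set and $\Psi$ a nonempty finite family of real-valued functions on $Z$. Following \cite[Section 2]{CHRS18}, the {\em inf-extension} of $\psi \in \Psi$ and the {\em hull} of a nonempty set $A \subseteq Z$ are given by
\[
\psi^\triup(A) = \inf_{z \in A} \psi(z) \quad \text{and} \quad
\cl_\Psi A = \cb{z \in Z \mid \forall \psi \in \Psi \colon \psi^\triup(A) \leq \psi(z)}.
\]
(The preorder on $Z$ required in \cite{CHRS18} is equality here.) One always has $A \subseteq \cl_\Psi A$, and $A$ is {\em $\Psi$-closed} if the two sets coincide. We say that $\psi$ {\em separates $z$ from $A$} if $\psi(z) < \psi^\triup(A)$. Thus, $z \notin \cl_\Psi A$ if, and only if, some member of $\Psi$ separates $z$ from $A$.

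Collections of sets are always ordered by $\supseteq$.

\begin{lemma}
\label{LemClosedDim}
If $\A$ is a nonempty collection of nonempty $\Psi$-closed sets, then $\dim \A \leq |\Psi|$.
\end{lemma}

{\sc Proof.} We check that the inf-extensions represent $\A$. If $A \supseteq B$, then $\psi^\triup(A) \leq \psi^\triup(B)$ for all $\psi \in \Psi$. Conversely, these inequalities give $\psi^\triup(A) \leq \psi(z)$ for all $z \in B$ and $\psi \in \Psi$, hence $B \subseteq \cl_\Psi A = A$. \pend

\medskip The lemma is a restatement of the first part of \cite[Proposition 2.3]{CHRS18}. In dimension theory, realizing an inclusion order through orderings of the ground set goes back to Dushnik \cite{Dushnik50}.

\begin{example}
\label{ExUpperSets}
Let $\Phi$ represent $Q$ and set $a(q) = \cb{q' \in Q \mid q \leq q'}$. Then $\vp^\triup(a(q)) = \vp(q)$ for all $\vp \in \Phi$, and $q \leq q'$ is equivalent to $a(q) \supseteq a(q')$. So $Q$ is isomorphic to the collection of the $\Phi$-closed sets $a(q)$.
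\end{example}

\begin{remark}
\label{RemProducts}
Let $\A_1, \ldots, \A_p$ be collections of nonempty subsets of $Z_1, \ldots, Z_p$. Since inclusion between nonempty Cartesian products holds factor by factor, the poset $\A_1 \times \ldots \times \A_p$ is isomorphic to the collection of all sets $A_1 \times \ldots \times A_p$ with $A_l \in \A_l$. For a function of the form $\theta(z_1, \ldots, z_p) = \sum_l \psi_l(z_l)$ one has
\[
\theta^\triup(A_1 \times \ldots \times A_p) = \sum_{l=1}^p \psi_l^\triup(A_l).
\]
\end{remark}

Lower bounds will come from graphs. These are finite, undirected and without loops. The set of neighbors of a vertex $v$ is denoted by $N(v)$, and $N[v] = N(v) \cup \cb{v}$. The chromatic number of $G$ is $\chi(G)$. A homomorphism is a map between vertex sets which sends edges to edges. If $G$ has vertex set $V$ and no isolated vertices, we set
\[
\NB(G) = \cb{\cb{v} \mid v \in V} \cup \cb{N(v) \mid v \in V}.
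\]
This is a variant of the adjacency poset of $G$, for which the next estimate is well known (see \cite{FelsnerLiTrotter10}).

\begin{lemma}
\label{LemChromatic}
It holds $\dim \NB(G) \geq \chi(G)$.
\end{lemma}

{\sc Proof.} Let $\Phi$ represent $\NB(G)$. Since $N(v) \not\supseteq \cb{v}$, each vertex $v$ can be colored by some $\vp \in \Phi$ with $\vp(N(v)) > \vp(\cb{v})$. If adjacent vertices $v, w$ had the same color $\vp$, then
\[
\vp(N(v)) > \vp(\cb{v}) \geq \vp(N(w)) > \vp(\cb{w}) \geq \vp(N(v)),
\]
which is impossible. \pend

\begin{example}
For the complete graph on $n \geq 3$ vertices, $\NB(G)$ is the standard example of a poset of dimension $n$. Its square has dimension $2n-2$ by \cite{Trotter85}. A large chromatic number alone is therefore not enough for our purpose.
\end{example}

The symmetry of adjacency gives a conjugation for functions on $V$. For $\psi \colon V \to \R$, define $\psi^* \colon V \to \R$ by $\psi^*(v) = -\psi^\triup(N(v))$.

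\begin{lemma}
\label{LemConjugate}
Let $v, w \in V$, possibly equal. If $\psi$ separates $v$ from $N(w)$, then $\psi^*$ separates $w$ from $N(v)$.
\end{lemma}

{\sc Proof.} The assumption means $\psi^*(w) < -\psi(v)$. Each $x \in N(v)$ satisfies $v \in N(x)$ and therefore $\psi^*(x) \geq -\psi(v)$. \pend

\section{Graphs with almost closed neighborhoods}
\label{SecGraphs}

By Lemmas \ref{LemClosedDim} and \ref{LemChromatic}, at least $\chi(G)$ functions are needed to make all sets in $\NB(G)$ closed. The result of this section says that, after passing to a larger graph with the same chromatic number, six functions do everything except separating $v$ from $N(v)$. They even do the latter for six whole color classes, and this is what will make the main theorem exact.

\begin{theorem}
\label{ThmSix}
Let $H$ be a graph with $\chi(H) = n \geq 6$ and $\kappa$ a proper coloring of $H$ with the colors $1, \ldots, n$. Then there are a graph $G$ without isolated vertices, a homomorphism $\pi \colon G \to H$ and a family $\Psi$ of six real-valued functions on the vertex set $V$ of $G$ such that

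(a) $\chi(G) = n$,

(b) $\cb{v}$ is $\Psi$-closed for all $v \in V$,

(c) $\cl_\Psi N(v) \subseteq N[v]$ for all $v \in V$,

(d) $N(v)$ is $\Psi$-closed whenever $\kappa(\pi(v)) \leq 6$.
\end{theorem}

We first describe the graph and establish three lemmas about it.

Let $W$ be a nonempty finite set. Take a word of length $D$ over $W \cup \cb{\ast}$ in which the extra symbol $\ast$ occurs at least once. Replacing every $\ast$ by $w$ defines an injective map $\ell \colon W \to W^D$, $w \mapsto \ell(w)$, and such maps are called {\em lines}. The Hales--Jewett theorem \cite{HalesJewett63} states that for all $W$ and $r \geq 1$ there is $D$ such that every map $W^D \to \cb{1, \ldots, r}$ is constant on the image of some line. We will also use the following observation: if $W$ has any linear order and $W^D$ the corresponding lexicographic order, then every line is strictly increasing.

List the vertices of $H$ as $h_1, \ldots, h_M$ in such a way that $h_1, \ldots, h_{M_0}$ are those of color 1 or 2. All $n$ colors occur, so $M_0 \geq 2$. Let $H_j$ be the subgraph induced by $h_1, \ldots, h_j$. We define graphs $G_j$ with vertex sets $V_j$, homomorphisms $\pi \colon G_j \to H_j$ and relations $\sqsubseteq$ on $V_j$ by recursion.

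The graph $G_1$ has a single vertex $v$, with $\pi(v) = h_1$ and $v \sqsubseteq v$. For $j \geq 2$, choose $D$ according to the Hales--Jewett theorem for $W = V_{j-1}$ and $r = n-1$. Set $U = W^D$, let $\LL$ be the set of lines, and let $V_j$ be the disjoint union of $U$ and $\LL \times V_{j-1}$. The sets $\cb{\ell} \times V_{j-1}$ are called the {\em copies}. There are two kinds of edges:
\begin{itemize}
\item $(\ell, v)$ is joined to $(\ell, w)$ if $v$ and $w$ are adjacent in $G_{j-1}$;
\item $(\ell, v)$ is joined to $\ell(v) \in U$ if $\pi(v)$ and $h_j$ are adjacent in $H$.
\end{itemize}
A homomorphism is given by $\pi(\ell, v) = \pi(v)$ and $\pi(u) = h_j$ for $u \in U$. The relation $\sqsubseteq$ on $V_j$ consists of the pairs
\[
w \sqsubseteq u \;\; \text{for} \;\; w \in V_j, \, u \in U \qquad \text{and} \qquad
(\ell, w) \sqsubseteq (\ell, v) \;\; \text{for} \;\; \ell \in \LL, \, w \sqsubseteq v \text{ in } V_{j-1}.
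\]
By the {\em color} of $v \in V_j$ we mean $\kappa(\pi(v))$. Adjacent vertices have different colors.

\begin{lemma}
\label{LemRamsey}
It holds $\chi(G_M) = n$.
\end{lemma}

{\sc Proof.} The coloring $\kappa \circ \pi$ gives $\chi(G_M) \leq n$. For the converse, we prove the following claim by induction on $j$. Let sets $L(h) \subseteq \cb{1, \ldots, n-1}$ be assigned to the vertices of $H_j$. If $G_j$ has a proper coloring $c$ with $c(v) \in L(\pi(v))$ for all $v$, then $H_j$ has a proper coloring $c'$ with $c'(h) \in L(h)$ for all $h$.

This is clear for $j=1$. For $j \geq 2$, there is a line $\ell$ on whose image $c$ has a constant value $b$, and $b \in L(h_j)$. Set $L'(h) = L(h) \setminus \cb{b}$ if $h$ is adjacent to $h_j$, and $L'(h) = L(h)$ otherwise. Because of the edges of the second kind, $v \mapsto c(\ell, v)$ is a proper coloring of $G_{j-1}$ with $c(\ell, v) \in L'(\pi(v))$. By induction, $H_{j-1}$ has a proper coloring from the sets $L'(h)$. It extends to $H_j$ by $c'(h_j) = b$, which proves the claim.

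Now take $j = M$ and $L(h) = \cb{1, \ldots, n-1}$ for all $h$. Since $\chi(H) = n$, the graph $G_M$ has no proper coloring with $n-1$ colors. \pend

\medskip The next lemma deals with pairs of vertices which are related by $\sqsubseteq$, and the one after it with all other pairs.

\begin{lemma}
\label{LemRelated}
For any two different colors $b, b'$ there is a linear order on $V_M$ such that

(i) each vertex of color $b$ precedes all its neighbors, and each vertex of color $b'$ follows all its neighbors;

(ii) if $w \sqsubseteq v$ and $w \notin N[v]$, then $w$ precedes all elements of $N[v]$ or follows all of them.
\end{lemma}

{\sc Proof.} We construct such an order on each $V_j$. The case $j = 1$ is trivial. Given the order on $V_{j-1}$, order $U$ lexicographically. The blocks
\[
B_u = \cb{u} \cup \cb{(\ell, v) \in \LL \times V_{j-1} \mid \ell(v) = u}, \quad u \in U,
\]
form a partition of $V_j$, and $N[u] \subseteq B_u$. Arrange the blocks one after the other in the order of $U$.

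Inside $B_u$, begin with those neighbors $x$ of $u$ for which $x$ has color $b$ or $u$ has color $b'$. Continue with $u$, then with the other neighbors of $u$, and finish with the rest of $B_u$. If a neighbor $x$ has been placed before $u$, then $x$ does not have color $b'$ and $u$ does not have color $b$, since $b \neq b'$ and $x$, $u$ have different colors. Hence all edges of the second kind comply with (i).

Every line is strictly increasing. Therefore, different vertices of a copy lie in different blocks, and each copy is ordered in the same way as $V_{j-1}$. In particular, the edges of the first kind comply with (i).

For $v \in U$, statement (ii) holds because $N[v]$ is an interval of the new order. Otherwise, $v = (\ell, v')$ and $w = (\ell, w')$ where $w' \sqsubseteq v'$ and $w' \notin N[v']$ in $G_{j-1}$. By induction, $w$ precedes or follows the whole set $\cb{\ell} \times N[v']$, which contains $v$. The only further element which $N[v]$ can have is $\ell(v')$. It lies in the block of $v$, whereas $w$ lies in another block. So $w$ is on the same side of $\ell(v')$ as of $v$. \pend

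\begin{lemma}
\label{LemUnrelated}
There are linear orders $<_1$ and $<_2$ on $V_M$ such that

(i) for $b \in \cb{1,2}$, each vertex of color $b$ precedes all its neighbors in $<_b$;

(ii) if neither $w \sqsubseteq v$ nor $v \sqsubseteq w$, then $w$ precedes all elements of $N(v)$ in at least one of the two orders.
\end{lemma}

{\sc Proof.} We construct orders on $V_j$ which satisfy (ii) for all $j$, and (i) for $j \geq M_0$. For $j=1$ there is nothing to show.

Let $j \geq 2$. To obtain $<_1$, arrange the copies one after the other in some order, use the previous order $<_1$ inside each copy, and put $U$ at the end. To obtain $<_2$, arrange the copies in the opposite order, use the previous order $<_2$ inside each copy, and again put $U$ at the end.

Take $v, w$ as in (ii). Neither of them belongs to $U$, and $N(v)$ is contained in the union of $U$ and the copy of $v$. If $v$ and $w$ lie in different copies, then the copy of $w$ comes first in one of the two orders, which gives (ii). If they lie in the same copy, then (ii) follows by induction since $U$ comes last. For $j > M_0$, property (i) is inherited as well, because the vertices of $U$ come last and have neither color 1 nor color 2.

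For $j = M_0$, the orders just constructed are modified before the recursion continues. At this stage, all vertices have color 1 or 2. For $b \in \cb{1,2}$, move the vertices of color $b$ to the front of $<_b$ and keep the order within each color class. Then (i) is true. To see that (ii) survives, assume first that $v$ and $w$ have the same color $b$. The elements of $N(v)$ have the other color, so $w$ precedes them in $<_b$. If $v$ and $w$ have different colors, then $\cb{w} \cup N(v)$ lies in one color class, on which neither order has changed. \pend

\medskip {\sc Proof of Theorem \ref{ThmSix}.} Let $G$ be $G_M$ with its isolated vertices removed. This changes neither the chromatic number nor the neighborhoods of the remaining vertices, so (a) follows from Lemma \ref{LemRamsey}.

A linear order on $V_M$ defines an injective function on $V$ which assigns to each vertex its position. Let $\alpha_1, \alpha_2$ be the functions obtained from Lemma \ref{LemUnrelated}. Let $\tau$ and $\sigma$ be those obtained from Lemma \ref{LemRelated} for $(b, b') = (3,4)$ and $(b, b') = (5,6)$, respectively. Define
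\[
\Psi = \cb{\alpha_1, \; \alpha_2, \; \tau, \; -\tau, \; \sigma^*, \; (-\sigma)^*}.
\]
If $w \neq v$, then $\tau$ or $-\tau$ separates $w$ from $\cb{v}$. This is (b).

For (c), take $w \notin N[v]$, so that also $v \notin N[w]$. If $w \sqsubseteq v$, then $\tau$ or $-\tau$ separates $w$ from $N(v)$ by Lemma \ref{LemRelated} (ii). If $v \sqsubseteq w$, then $\sigma$ or $-\sigma$ separates $v$ from $N(w)$ for the same reason, and $\sigma^*$ or $(-\sigma)^*$ separates $w$ from $N(v)$ by Lemma \ref{LemConjugate}. In the remaining case, $\alpha_1$ or $\alpha_2$ separates $w$ from $N(v)$ by Lemma \ref{LemUnrelated} (ii).

Finally, by part (i) of the two lemmas, a vertex $v$ of color $1, 2, 3, 4, 5, 6$ is separated from $N(v)$ by $\alpha_1, \alpha_2, \tau, -\tau, \sigma, -\sigma$, respectively. Lemma \ref{LemConjugate} with $w = v$ allows us to replace the last two functions by their conjugates. Together with (c), this proves (d). \pend

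\begin{remark}
Attaching many copies of a graph to a new independent set is Tutte's method \cite{Descartes54}, and doing so for one part after the other is the pattern of the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NesetrilRodl79}. Davies \cite{Davies21} combined Tutte's method with Gallai's theorem to obtain intersection graphs of boxes in $\R^3$ with large girth and chromatic number. His construction suggested the use of three pairs of functions. The additional features needed here are the homomorphism into a prescribed graph $H$ with the same chromatic number, and property (d).
\end{remark}

\section{Approximate infimizers and the dimension of products}
\label{SecProducts}

The following is the special case of \cite[Definition 3.1]{CHRS18} for the function $z \mapsto \cl_\Gamma\cb{z}$ on a finite set $A$.

\begin{definition}
Let $\Gamma$ be a family of real-valued functions on a finite set $Z$, let $A \subseteq Z$ and $\eps \geq 0$. A nonempty set $B \subseteq A$ is an $(\eps, \Gamma)$-infimizer of $A$ if
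\[
\forall \gamma \in \Gamma \colon \gamma^\triup(B) \leq \gamma^\triup(A) + \eps.
\]
\end{definition}

We now choose the graph $H$ in Theorem \ref{ThmSix}. It is essential below that neither the margin in (ii) nor the range of the functions $\gamma_i$ depends on $\eps$.

\begin{proposition}
\label{PropTwoFamilies}
Let $n \geq 7$ and $\eps > 0$. There are a finite set $V$, a collection $\A$ of nonempty subsets of $V$ with $\dim \A \geq n$, a family $\Psi$ of six real-valued functions on $V$ and a family $\Gamma$ of functions $\gamma_7, \ldots, \gamma_n \colon V \to [-n, n]$ such that for all $A \in \A$:

(i) $\cb{v}$ is an $(\eps, \Gamma)$-infimizer of $A$ for each $v \in A$;

(ii) for each $v \in (\cl_\Psi A) \setminus A$ there is $i \in \cb{7, \ldots, n}$ with $\gamma_i(v) \leq \gamma_i^\triup(A) - 1$.
\end{proposition}

{\sc Proof.} Set $\delta = \frac{1}{4}\min\cb{\eps, 1}$ and
\[
S = \cb{z \in \R^n \mid z_1 + \ldots + z_n = 0, \; \norm{z} = n}.
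\]
As the vertex set of $H$, take a finite subset of $S$ such that every point of $S$ is within distance $\delta$ of a vertex in the maximum norm. Two vertices $z, z'$ are adjacent if $\norm{z + z'} \leq 2\delta$.

Every $z \in S$ has a coordinate which is at least 1. Indeed, either some coordinate equals $n$, or some coordinate equals $-n$ and the other $n-1$ add up to $n$. Let $\kappa(z)$ be the index of such a coordinate. If $\kappa(z) = \kappa(z')$, then $\norm{z+z'} \geq 2 > 2\delta$. Hence $H$ has no loops, and $\kappa$ is a proper coloring.

The Lyusternik--Shnirel'man theorem (see \cite[Theorem 2.1.1]{Matousek03}) states that if the $d$-dimensional sphere is covered by $d+1$ closed sets, then one of them contains two antipodal points. By radial projection, it applies to $S$ with $d = n-2$. Suppose the vertices of $H$ are divided into $n-1$ classes. The closed $\delta$-neighborhoods of the classes cover $S$. So there are $y \in S$ and vertices $z, z'$ in the same class with $\norm{z - y} \leq \delta$ and $\norm{z' + y} \leq \delta$. These vertices are adjacent. Consequently, $\chi(H) = n$.

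Take $G$, $V$, $\pi$ and $\Psi$ from Theorem \ref{ThmSix} and set $\A = \NB(G)$. Then $\dim \A \geq n$ by Lemma \ref{LemChromatic}. Define $\gamma_i(v) = -\pi(v)_i$, the negative of the $i$-th coordinate of $\pi(v) \in S$. Since $\pi$ is a homomorphism,
\begin{equation}
\label{EqAntipodal}
\forall w \in N(v) \colon |\gamma_i(w) + \gamma_i(v)| \leq 2\delta.
\end{equation}

If $A$ is a singleton, then (i) is trivial and (ii) is void by Theorem \ref{ThmSix} (b). Let $A = N(v)$. By \eqref{EqAntipodal}, two values of $\gamma_i$ on $A$ differ by at most $4\delta \leq \eps$, which gives (i). By Theorem \ref{ThmSix} (c), (d), the only possible element of $(\cl_\Psi A) \setminus A$ is $v$, and it can only occur if $i = \kappa(\pi(v)) \geq 7$. In this case $\gamma_i(v) \leq -1$, and \eqref{EqAntipodal} yields $\gamma_i^\triup(A) \geq 1 - 2\delta \geq 0$. This proves (ii). \pend

\begin{remark}
The graph $H$ is a finite Borsuk graph, a classical construction due to Erd\H{o}s and Hajnal (see \cite{Matousek03}). For small $\delta$, no short walk of odd length joins two vertices of the same color. Optimal colorings with this property were studied by Gy\'arf\'as, Jensen and Stiebitz \cite{GJS04} and, under the name of wide colorings, by Simonyi and Tardos \cite{SimonyiTardos06}. Conditions (i) and (ii) express this phenomenon in terms of inf-extensions.
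\end{remark}

We are now in a position to prove the main result.

\begin{theorem}
\label{ThmMain}
Let $Q$ be a finite poset, and let $n \geq \dim Q + 6$ and $k \geq 1$ be integers. Then there is a finite poset $P$ such that
\[
\dim(P \times Q) = \dim P = n \quad \text{and} \quad \dim(P^k \times Q) \leq n + 6(k-1).
\]
\end{theorem}

{\sc Proof.} Since $\dim Q \leq n-6$, there is a representing family $\vp_7, \ldots, \vp_n$ for $Q$, and we can assume that its members take values in $[0,1]$. As $Q$ is finite, there is $\rho \in (0,1]$ such that
\begin{equation}
\label{EqMargin}
q \not\leq q' \quad \Rightarrow \quad \exists i \colon \vp_i(q') \leq \vp_i(q) - \rho.
\end{equation}
Set $\lambda = 2n+1$ and choose $\eps > 0$ with
\begin{equation}
\label{EqEps}
\eps \sum_{l=1}^k \lambda^l < \rho.
\end{equation}
Take $V, \A, \Psi, \Gamma$ from Proposition \ref{PropTwoFamilies} and let $P = (\A, \supseteq)$. We shall show
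\begin{equation}
\label{EqUpper}
\forall p \in \cb{1, \ldots, k} \colon \dim(P^p \times Q) \leq 6p + (n-6).
\end{equation}
This suffices: the case $p = 1$ gives $n \leq \dim P \leq \dim(P \times Q) \leq n$, and the case $p = k$ is the second assertion.

On $Z = V^p \times Q$, let $\Theta$ be the family consisting of the $6p$ functions
\[
(v_1, \ldots, v_p, q') \mapsto \psi(v_l), \quad \psi \in \Psi, \; l = 1, \ldots, p,
\]
and the $n-6$ functions
\[
\theta_i(v_1, \ldots, v_p, q') = \vp_i(q') + \sum_{l=1}^p \lambda^l \gamma_i(v_l), \quad i = 7, \ldots, n.
\]
By Example \ref{ExUpperSets} and Remark \ref{RemProducts}, $P^p \times Q$ is isomorphic to the collection of the sets
\[
C = A_1 \times \ldots \times A_p \times a(q), \quad A_1, \ldots, A_p \in \A, \; q \in Q.
\]
In view of Lemma \ref{LemClosedDim}, \eqref{EqUpper} follows if each such $C$ is $\Theta$-closed. So let $z = (v_1, \ldots, v_p, q') \in Z \setminus C$. We have to separate $z$ from $C$. Again by Example \ref{ExUpperSets} and Remark \ref{RemProducts},
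\begin{equation}
\label{EqDifference}
\theta_i(z) - \theta_i^\triup(C) = \vp_i(q') - \vp_i(q) + \sum_{l=1}^p \lambda^l d_{il}
\quad \text{with} \quad d_{il} = \gamma_i(v_l) - \gamma_i^\triup(A_l).
\end{equation}
One always has $d_{il} \leq 2n$. If $v_l \in A_l$, then $d_{il} \leq \eps$ by Proposition \ref{PropTwoFamilies} (i). There are three cases.

First, assume $v_l \notin \cl_\Psi A_l$ for some $l$. Then some $\psi \in \Psi$ separates $v_l$ from $A_l$, and the corresponding member of $\Theta$ separates $z$ from $C$.

Secondly, assume $v_l \in \cl_\Psi A_l$ for all $l$, but $v_j \notin A_j$ for some $j$. Take the largest such $j$. By Proposition \ref{PropTwoFamilies} (ii), there is $i$ with $d_{ij} \leq -1$. Using \eqref{EqDifference}, the estimate \eqref{EqEps} for the terms with $l > j$, and the identity $2n\sum_{l=1}^{j-1} \lambda^l = \lambda^j - \lambda$, one gets
\[
\theta_i(z) - \theta_i^\triup(C) \leq 1 + (\lambda^j - \lambda) - \lambda^j + \rho \leq 2 - \lambda < 0.
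\]

Finally, assume $v_l \in A_l$ for all $l$. Since $z \notin C$, one has $q \not\leq q'$. For the index $i$ from \eqref{EqMargin}, it follows from \eqref{EqDifference} and \eqref{EqEps} that
\[
\theta_i(z) - \theta_i^\triup(C) \leq -\rho + \eps\sum_{l=1}^p \lambda^l < 0.
\]
Thus $z \notin \cl_\Theta C$ in all cases. \pend

\begin{corollary}
\label{CorKT}
For every finite poset $Q$ there is a finite poset $P$ with
\[
\dim P + \dim Q - \dim(P \times Q) = \dim Q.
\]
In particular, the Kelly--Trotter conjecture \eqref{EqKT} is false, and it remains false if 2 is replaced by any other constant.
\end{corollary}

{\sc Proof.} Apply Theorem \ref{ThmMain} with $n = \dim Q + 6$, and recall that there are finite posets of arbitrarily large dimension. \pend

\medskip For $1 \leq m \leq n$, let $\mathcal D(m,n)$ be the set of all numbers $\dim(P \times Q)$ with $\dim P = n$ and $\dim Q = m$. The next proof uses three standard facts (see \cite{Trotter92}). The cube $\cb{0,1}^m$ has dimension $m$. Deleting a point lowers the dimension by at most one, a result of Hiraguchi. The disjoint union of posets $P_1$, $P_2$ has dimension $\max\cb{2, \dim P_1, \dim P_2}$.

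\begin{corollary}
\label{CorValues}
Let $1 \leq m \leq n$ and $n' = \max\cb{n, m+6}$. Then
\[
n \leq \min \mathcal D(m,n) \leq n',
\]
and $\mathcal D(m,n)$ contains every integer $r$ with $n' \leq r \leq m+n$. In particular,
\[
\mathcal D(m,n) = \cb{n, n+1, \ldots, n+m} \quad \text{whenever} \quad n \geq m+6.
\]
\end{corollary}

{\sc Proof.} Let $Q = \cb{0,1}^m$. Theorem \ref{ThmMain} provides $P'$ with $\dim(P' \times Q) = \dim P' = n'$. Deleting points one at a time, one arrives at a subposet $P_0$ of $P'$ with $\dim P_0 = n$, and $\dim(P_0 \times Q) \leq n'$. Together with \eqref{EqTrivial}, this gives the first claim.

Let $n' \leq r \leq m+n$, so that $6 \leq r-m \leq n$. The disjoint union $P$ of $P_0$ and $\cb{0,1}^{r-m}$ has dimension $n$. The product $P \times Q$ is the disjoint union of $P_0 \times Q$ and $\cb{0,1}^r$, so its dimension is $r$. The last claim now follows from \eqref{EqTrivial}. \pend

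\begin{corollary}
\label{CorPowers}
For all $n, k \geq 1$ there is a finite poset $P$ with $\dim P = n$ and $\dim P^k \leq n + 6(k-1)$. In particular, there is one with $\dim P = n$ and $\dim(P \times P) \leq n+6$.
\end{corollary}

{\sc Proof.} For $n \geq 7$, apply Theorem \ref{ThmMain} to the one-point poset $Q$. For $n \leq 6$, every poset of dimension $n$ satisfies $\dim P^k \leq kn \leq n + 6(k-1)$ by \eqref{EqTrivial}. \pend

\medskip The bound $n+6$ should be compared with the value $2n-2$ from \cite{Trotter85}, which would be the smallest possible one under \eqref{EqKT}.

\begin{remark}
There is no conflict with Baker's theorem. If $Q = \cb{0,1}^m$ and a least and a greatest element are adjoined to the poset $P$ from Theorem \ref{ThmMain}, then the dimension of the product jumps from $n$ to $n+m$. The argument above does not apply to the whole lattice of closed sets, since Remark \ref{RemProducts} fails for the empty set and Proposition \ref{PropTwoFamilies} (i) fails for $A = V$ if $\eps$ is small.
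\end{remark}

\begin{remark}
Some gap between $n$ and $\dim Q$ is necessary in Theorem \ref{ThmMain}. Indeed, a poset $P$ of dimension at least three contains a two-element chain, so $P \times \cb{0,1}^m$ contains $\cb{0,1}^{m+1}$. For the same reason $\dim P^k \geq k$, so a term which is linear in $k$ cannot be avoided in Corollary \ref{CorPowers}. We do not claim that the constant 6 is optimal. For $0 \leq n-m \leq 5$, Corollary \ref{CorValues} determines $\min \mathcal D(m,n)$ only up to an error of $6 - (n-m)$. In particular, it is not decided here whether $\dim(P \times P) = \dim P$ is possible for a poset of dimension at least four.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bergman23}
G.~M. Bergman, Some frustrating questions on dimensions of products of posets, arXiv preprint, 2023.

\bibitem{CHRS18}
G.~Crespi, A.~H. Hamel, M.~Rocca and C.~Schrage, Set relations and approximate solutions in set optimization, arXiv preprint, December 2018.

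\bibitem{Davies21}
J.~Davies, Box and segment intersection graphs with large girth and chromatic number, {\em Advances in Combinatorics} 2021:7.

\bibitem{Descartes54}
B.~Descartes, Solution to advanced problem no.~4526, {\em Amer. Math. Monthly} 61 (1954), 352.

\bibitem{Dushnik50}
B.~Dushnik, Concerning a certain set of arrangements, {\em Proc. Amer. Math. Soc.} 1 (1950), 788--796.

\bibitem{DushnikMiller41}
B.~Dushnik and E.~W. Miller, Partially ordered sets, {\em Amer. J. Math.} 63 (1941), 600--610.

\bibitem{FelsnerLiTrotter10}
S.~Felsner, C.~M. Li and W.~T. Trotter, Adjacency posets of planar graphs, {\em Discrete Math.} 310 (2010), 1097--1104.

\bibitem{GJS04}
A.~Gy\'arf\'as, T.~Jensen and M.~Stiebitz, On graphs with strongly independent color-classes, {\em J. Graph Theory} 46 (2004), 1--14.

\bibitem{HalesJewett63}
A.~W. Hales and R.~I. Jewett, Regularity and positional games, {\em Trans. Amer. Math. Soc.} 106 (1963), 222--229.

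\bibitem{KellyTrotter82}
D.~Kelly and W.~T. Trotter, Dimension theory for ordered sets, in: I.~Rival (ed.), {\em Ordered Sets}, Reidel, 1982, 171--211.

\bibitem{Matousek03}
J.~Matou\v{s}ek, {\em Using the Borsuk--Ulam Theorem}, Springer, 2003.

\bibitem{NesetrilRodl79}
J.~Ne\v{s}et\v{r}il and V.~R\"odl, A short proof of the existence of highly chromatic hypergraphs without short cycles, {\em J. Combin. Theory Ser. B} 27 (1979), 225--227.

\bibitem{Ok02}
E.~A. Ok, Utility representation of an incomplete preference relation, {\em J. Econom. Theory} 104 (2002), 429--449.

\bibitem{Reuter89}
K.~Reuter, On the dimension of the Cartesian product of relations and orders, {\em Order} 6 (1989), 277--293.

\bibitem{SimonyiTardos06}
G.~Simonyi and G.~Tardos, Local chromatic number, Ky Fan's theorem, and circular colorings, {\em Combinatorica} 26 (2006), 587--626.

\bibitem{Trotter85}
W.~T. Trotter, The dimension of the Cartesian product of partial orders, {\em Discrete Math.} 53 (1985), 255--263.

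\bibitem{Trotter92}
W.~T. Trotter, {\em Combinatorics and Partially Ordered Sets: Dimension Theory}, Johns Hopkins University Press, 1992.

\end{thebibliography}

\end{document}
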